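# Melting of the spin-Mott state: a proof of counterflow order at two atoms per site

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two-component bosons in a deep square or cubic lattice, with two atoms per site, have two distinct insulating ground states. When the pairing energy is a large multiple of the superexchange energy, the ground state is the spin-Mott state. When it is a small multiple, the ground state is a counterflow superfluid whose spontaneous in-plane magnetization is close to saturation. The charge gap stays open throughout. The proof treats the Bose–Hubbard Hamiltonian itself, with no effective spin model, mean-field approximation, or occupation cutoff.

---

A Mott insulator of two-component bosons has a frozen density, but its spin is free to order. De Hond *et al.* prepared such an insulator with two atoms per site in the spin-Mott state, where a pairing energy $D$ places one atom of each kind on every site [1]. They described it by a single-site thermal model and a mean-field phase diagram, both of which give a spin gap of order $D$ for every $D>0$. Once $D$ falls to the superexchange scale, however, the pairs are expected to melt into a counterflow superfluid, or $xy$ ferromagnet. This expectation rests on effective spin models, mean-field theory and numerics [2–4]. Counterflow correlations have since been observed in finite samples [5].

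Proving that this order survives in the thermodynamic limit is harder. At $D=0$ the ground state is fully polarized [6], but it is gapless, and reflection positivity is not available for quantum ferromagnets [7]. Two recent results come closest. Spontaneous magnetization has been proved for the exactly isotropic Heisenberg ferromagnet at low temperature in dimensions $d\ge3$ [8]. Néel order has been proved for the fermionic Hubbard model, with a reflection-positive antiferromagnet as input [9]. Neither covers an anisotropic ferromagnet of mobile bosons.

In this Letter we establish both phases at the filling of Ref. [1], and we locate the change between them up to constant factors. On a periodic hypercubic lattice of $V$ sites, the Hamiltonian is

$$
H=-t\sum_{\langle ij\rangle}\big(a_i^\dagger a_j+b_i^\dagger b_j+\mathrm{H.c.}\big)+\sum_i\Big[\frac U2(n_i-2)^2-D\,n_i^an_i^b\Big]. \tag{1}
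$$

Here $n_i=n_i^a+n_i^b$ and $D=U-U_{AB}$. Up to a constant and a chemical potential, this is the model of Ref. [1] in $d$ dimensions. We write $J=4t^2/U$, $S^z_i=(n_i^a-n_i^b)/2$ and $S_i^x=(a_i^\dagger b_i+b_i^\dagger a_i)/2$.

Let $E(\mathcal N)$ be the ground energy with $\mathcal N$ atoms. Let $e(h)$ be the ground energy per site of $H-h\sum_iS_i^x$ at $\mathcal N=2V$, in the limit $V\to\infty$, which exists by the usual subadditivity. The counterflow order parameter is

$$
m=\lim_{h\downarrow0}\,[e(0)-e(h)]/h .
$$

It is the value of $\langle a_i^\dagger b_i\rangle$ left behind by an infinitesimal Rabi coupling, and $0\le m\le1$.

**Theorem.** *Let $d\ge2$ and $\epsilon>0$. There are constants $c,C>0$ such that the following hold for $0<t\le cU$.*

*(i) For $0\le D\le U$, the charge gap obeys $E(2V+1)+E(2V-1)-2E(2V)\ge U/4$.*

*(ii) For $CJ\le D\le U$, we have $m=0$. A total spin $S^z=M$ costs at least $D|M|/4$, and the ground-state pairing fraction is at least $1-CJ/D$.*

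*(iii) For $0\le D\le cJ$, we have $m\ge1-\epsilon$.*

Part (iii) is the main result. Parts (i) and (ii) follow from standard worldline estimates in the spirit of Ref. [10]. They are proved in the Supplemental Material, as are the four lemmas below. Constants $c,C$ may change from line to line and never depend on $V$.

***Worldlines and loops.*** We identify $n$ atoms on a site with the symmetric subspace of $n$ qubits with basis $A,B$. Let $|\pm\rangle=(|A\rangle\pm|B\rangle)/\sqrt2$, and let $|\Omega\rangle$ have two atoms in $|+\rangle$ on every site. We expand $Z=\langle\Omega|e^{-\beta H}|\Omega\rangle$ in $t$ and $D$. Two kinds of event occur:

- A *hop* from $i$ to $j$, summed over species, moves one qubit with amplitude $t\sqrt{n_i(n_j+1)}$.
- A *bar* applies $|\omega\rangle\langle\omega|$, with $|\omega\rangle=|AB\rangle+|BA\rangle$, to two qubits of a site. Its amplitude is $Dn(n-1)/4$.

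A *history* is a list of events and their times. Between consecutive events at a site, its qubits are symmetrized. We represent this by a *vertex*, at which the qubit lines undergo an independent uniform permutation. Expectation over these permutations is written $\mathbb E_0$.

The lines turn around at bars. They join into closed loops and into *strands* that end on the boundary $\tau\in\{0,\beta\}$. Summing over $A$ and $B$ gives a factor 2 for each closed loop and 1 for each strand, as in the loop representations of spin systems [11]. Thus $Z$ is an integral of $\mathbb E_0[2^{\#\text{closed loops}}]$ over histories, with positive weights.

In the $\pm$ basis, every strand carries $+$ and every closed loop carries an independent fair sign. For a fixed history, let $r_e$ be the probability that the line $e$ lies on a closed loop. Then

$$
\langle\sigma^x_e\rangle=1-r_e . \tag{2}
$$

We must show that $r_e$ is small for most lines of most histories. We often use the fact that a transposition at one vertex changes the loop weight by at most a factor 2.

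***Regular regions.*** We measure time in units of $1/J$. An *exchange* is a pair of hops $i\to j\to i$ between doubly occupied sites, lasting at most $t/U$, with no intervening event on those sites. We treat it as an instantaneous gate on four lines. A space-time region is *$k$-regular* if:

- its only events are exchanges, and $n=2$ outside them;
- every bond has an exchange in every time interval of length $k$;
- no unit time interval contains a chain of $k$ or more successive exchanges, each sharing a site with the previous one.

Take large integers $\nu,R,k_*$, and set $L=\nu^{k_*}$, $K=\lceil\log^2L\rceil$ and $\ell=K^{200}$. The symbol $\lesssim$ hides a constant times a fixed power of $K$.

A *mixer* is a cube of side $R$ that is isolated from its surroundings for a unit of time. It undergoes a prescribed sequence of exchanges, long enough that the resulting permutation of its $2R^d$ lines has $\mathbb E_0$-probabilities within a factor 2 of uniform. We also require that, for each integer $0\le s\le K^{100}$, the region earlier than the mixer and within distance $10(R+s)$ of it be $(R+s)^{0.01}$-regular.

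Tile space-time by nested *level-$k$ boxes* of side $\ell\nu^k$ and duration $\ell(2\nu)^k$. Level-0 boxes are called *blocks*. We take the whole system to be one box, whose level tends to infinity. A level-$k_*$ box is *regular* if it and its neighbors form a $K$-regular region with a mixer in every block.

**Lemma 1.** *Fix $\nu$ and a large $R$. If $k_*$ is large, and $t/U$ and $D/J$ are then small enough, any $n$ given level-$k_*$ boxes are all irregular with probability at most $L^{-n}$.*

The next estimate excludes sharp walls in $r$, whatever the history is elsewhere.

**Lemma 2.** *There is $\alpha=\alpha(d)>0$ with the following property. In a regular box, the number of blocks such that $r$ varies by more than $\delta$ within three blocks of them is $\lesssim\delta^{-2}2^{k_*}L^{d-\alpha}$.*

A *path* is a sequence of lines $e_0,e_1,\dots$ in which consecutive lines coincide or share a vertex with at most three incoming lines. The central estimate says that a mixer is almost perfectly ordered if well-spread paths join it to the boundary through a fairly ordered region.

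**Lemma 3.** *There is an absolute constant $r_0>0$ with the following property. Suppose a random path runs from the incoming lines of a mixer to the boundary and uses only lines with $r_e\le r_0$. Suppose also that*

$$
\mathbb E\sum_j(j+1)^{8/5}\,\mathbf 1[e_j=e]\le C_0R^{-1/4}\quad\text{for every line }e. \tag{3}
$$

*If $R$ is large, depending on $C_0$, then some line of the mixer has $r_e\le CR^{-1/5}\log R$.*

Finally we need a way around bad places. Put $\theta=150^{-d}/16$. Given any set of bad blocks, call a level-$(k+1)$ box bad if it contains at least $\theta\nu^d$ bad level-$k$ boxes. Let $b_k$ be the fraction of level-$k$ boxes that are bad.

**Lemma 4.** *Let $\nu$ be large, and suppose the whole system is not bad. There is a set of "live" blocks, none of them bad, that omits at most a fraction $C_\nu\sum_kb_k$ of all blocks. From each live block, a random sequence of live blocks descends to the earliest layer. Each step goes down one layer and moves at most one column in each direction. The sequence visits any given block $s$ layers down with probability at most $C_\nu s^{-1.9}$.*

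***Building up the order.*** We now prove (iii). Set $\delta=\min(r_0/2,\epsilon/6)$. Choose $\nu$ so large that Lemma 4 applies and $\nu^\alpha\ge4/\theta$. Then choose $R$, then $k_*$, and last the bounds on $t/U$ and $D/J$. Call a block bad if it lies in an irregular box, or if $r$ varies by more than $\delta$ within three blocks of it.

We first show that most blocks are live. A bad level-$k$ box contains at least $(\theta\nu^d)^k$ bad blocks. Lemma 2 allows only $\lesssim2^{-k_*}(\theta\nu^d)^{k_*}$ bad blocks in a regular box, and $K$ is polynomial in $k_*$. So for large $k_*$ regular boxes are not bad, and they contribute $o(1)$ to $\sum_{k\le k_*}b_k$. By Lemma 1, irregular boxes contribute at most $(k_*+1)/L$ on average.

A bad box of level $k_*+j$ contains a binary tree of bad boxes with $2^j$ irregular leaves. Counting these trees bounds its probability by $(C_\nu/L)^{2^j}$. Hence the expected fraction of live blocks tends to 1 as $k_*\to\infty$, uniformly in the system size.

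Next we show, by induction on the time layer, that every live block contains a line with $r_e\le\delta$. This implies $r\le2\delta\le r_0$ within three blocks of it. In the earliest layer, the lines attached to the boundary have $r_e=0$.

For a later live block, pick a uniform site at the bottom of its mixer. Run the sequence of Lemma 4, and pick an independent uniform site on the bottom face of each subsequent block. Join these points by straight segments and round to the lattice. The position $s$ time units down equals any given site with probability at most

$$
C(R+s)^{-1.9}. \tag{4}
$$

Indeed, on the first segment the starting point gives the bound $CR^{-d}$ for $s\le R$, and the endpoint gives $Cs^{-d}$ for $s\ge R$. On later segments the bound is $C\ell^{-d}(s/\ell)^{-1.9}$.

To turn this trajectory into a path, cross each bond by descending to its most recent exchange and returning along the other site. By regularity, the unit step at depth $s$ uses at most $C(R+s)^{0.02}$ lines, each boundedly often. The index at that depth is therefore $j\le C(R+s)^{1.02}$. A given line serves at most $C(R+s)^{0.01}$ unit steps. Since

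$$
0.01+1.02\cdot\tfrac85-1.9<-\tfrac14,
$$

Eq. (3) holds with $C_0$ independent of $R$ and $k_*$. The path stays within three blocks of earlier live blocks, where $r\le r_0$. For large $R$, Lemma 3 completes the induction.

Exchanges occupy a fraction $\lesssim t/U$ of the time in live blocks, and Eq. (2) is never negative. The space-time average of $\langle S_i^x\rangle$ is thus at least $1-\epsilon$. The Rabi coupling is diagonal in the $\pm$ basis, so Jensen's inequality gives

$$
\langle\Omega|e^{-\beta(H-h\sum_iS^x_i)}|\Omega\rangle\ge Z\,e^{(1-\epsilon)h\beta V}.
$$

Equation (6) below gives $Z\ge C^{-V}e^{-\beta E(2V)}$. Letting the system grow, we obtain $e(h)\le e(0)-(1-\epsilon)h$ for every $h>0$. This proves (iii). ∎

***Discussion & conclusions.*** The spin-Mott state needs a pairing energy of order $t^2/U$, even at zero temperature. At a small multiple of that scale the transverse susceptibility is infinite, while the system remains incompressible. The $xy$ ferromagnet sought in Refs. [1,4] is therefore a true phase of Eq. (1) in two and three dimensions.

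Our constants are far too conservative to guide an experiment. We do not show that a single critical point separates the phases, and we do not address preparation times. Part (iii) does not apply to chains, where only algebraic order is expected [4].

Pins and stable polynomials were used for the isotropic ferromagnet in Ref. [8], and stability in transverse sources appears in Ref. [9]. Our minimization over tilts follows Gurvits's capacity method [13]. Well-spread random paths have a history in percolation and symmetry breaking [14], and our loop counting uses the familiar balance between splits and merges [15]. The new steps are Lemmas 2 and 3. They need neither translation invariance nor global SU(2) symmetry, which lets us apply them to each history separately.

---

## Supplemental Material

### Charge fluctuations

A *segment* is a time interval with $n\ne2$ between consecutive hops at a site. A *polymer* is a connected component of the graph whose nodes are hops and whose links are segments.

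**Tree bound.** Give each hop a constant times its amplitude, and give a segment of length $\tau$ the weight $e^{-U(n-2)^2\tau/8}$. Then the total weight of $k$-hop polymers away from the boundary, per site and unit time, is at most

$$
U(Ct/U)^k,\qquad k\ge2 . \tag{5}
$$

To see this, bound a hop amplitude by $t(n+1)$, where $n$ is the larger of the two occupations just before it. If $n\ge3$, assign the factor $n+1$ to that preceding segment. Each hop selects at most one earlier link, so the selected links form a forest.

Extend this forest to a spanning tree and discard the weights of the other links. Each tree link contributes at most

$$
\int_0^\infty\sup_{n\ne2}\,(n+1)e^{-U(n-2)^2\tau/8}\,d\tau\le C/U .
$$

A hop has at most four links, so there are at most $C^k$ choices of tree and bonds. This gives Eq. (5).

**Deleting a polymer.** At most $4k+b$ closed loops meet a polymer with $k$ hops and $b$ bars. All other closed loops survive its deletion. Its presence therefore raises the loop weight by at most $2^{4k+b}$.

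Summing over its bars multiplies a segment weight by at most $e^{Dn(n-1)\tau/2}\le e^{3D(n-2)^2\tau}$. For $D\le U/24$, the bars and the tree bound each use $U/8$ of the available coefficient $U/2$. This leaves $U/4$ to spare.

**Charge gap.** Define $Z_{\mathbf n}$ like $Z$, but with boundary occupations $\mathbf n$ that sum to $\mathcal N$. Polymers away from the boundary are neutral. Those touching it therefore have $\sum_i(n_i-2)^2\ge|\mathcal N-2V|$ at all times. Delete them, and apply the tree bound with roots at the $2V$ boundary points. This gives

$$
Z_{\mathbf n}\le C^Ve^{-\beta U|\mathcal N-2V|/8}Z .
$$

The matrix elements of $e^{-\beta H}$ in the occupation basis are nonnegative. Its trace at atom number $\mathcal N$ is therefore at most $2^{\mathcal N}\sum_{\mathbf n}Z_{\mathbf n}$, and

$$
e^{-\beta E(\mathcal N)}\le C^{V+\mathcal N}e^{-\beta U|\mathcal N-2V|/8}Z . \tag{6}
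$$

Since $Z\le e^{-\beta E(2V)}$, letting $\beta\to\infty$ proves (i) for $D\le U/24$.

### The spin-Mott phase

Up to a constant and a chemical potential, the on-site energy is

$$
\tfrac14(2U-D)(n-2)^2+D(S^z)^2\ \ge\ \tfrac14U(n-2)^2+D(S^z)^2 .
$$

Now expand in $t$ and $h$ in the occupation basis, with the all-$AB$ state on the boundary. Polymers are the components on which sites are not in the state $AB$. Their nodes are hops and spin flips. Their weights are positive and multiply, so deleting a polymer divides out exactly its own weight.

Reserve half of the energy, and apply the tree bound with the other half. A flip has amplitude at most $h(n+1)$ and selects a link in the same way as a hop. First span the clusters connected by segments with $n\neq2$. Then join these clusters by segments with $n=2$ and $S^z=\pm1$, each of which contributes $C/D$.

A cluster with hops has weight at most $CJ$ per unit time, and an isolated flip has weight at most $Ch$. The sum over polymers is thus a geometric series in $C(J+h)/D$. For $D\ge CJ$ it has three consequences.

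1. At $h=0$, polymers have total weight at most $CJ$ per site and unit time. The reserved energy absorbs a factor of their length at the price $C/D$. A given point is therefore covered with probability at most $CJ/D$. As $\beta\to\infty$, this bounds the pairing defect of the Perron–Frobenius ground state with $M=0$.

2. A polymer that contains a flip contains at least two. For small $h$, such polymers have total weight at most $C\beta Vh^2/D$. Deleting them gives $e(h)\ge e(0)-Ch^2/D$, so $m=0$.

3. In another sector, the polymers touching the boundary carry reserved energy at least $U|\mathcal N-2V|/8+D|M|/4$ at all times. The argument for Eq. (6) makes this a lower bound on the excitation energy.

This proves (ii) and the remaining case of (i).

### Probability of regular regions

Here we prove Lemma 1. Return to the loop expansion, with $J=1$. A *defect* is a polymer that is not an exchange, or a bar outside the polymers.

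By deletion, the joint densities of distinct defects are bounded by products of the weights used above. Their total weight per unit volume tends to zero with $t/U$ and $D$:

- polymers with $k\ge3$ contribute $O(t/U)$, by Eq. (5);
- two-hop polymers longer than $t/U$ contribute $O(e^{-cU/t})$;
- the remaining defects contain a bar and contribute $O(D)$.

Among $n$ boxes, choose $n'\ge cn$ whose slightly enlarged neighborhoods are well separated. Let $u(\gamma)$ count the neighborhoods touched by a defect $\gamma$. It is at most $C(1+k+\text{length of }\gamma)$. For any fixed $a$, the spare energy and the smallness of $t/U$ absorb the factor $e^{au(\gamma)}$. Writing $dw$ for the defect weights, we get

$$
\mathbb E\,e^{a\sum_\gamma u(\gamma)}\le\exp\int(e^{au(\gamma)}-1)\,dw(\gamma)\le e^{n'}
$$

once $t/U$ and $D$ are small. So defects touch half of the neighborhoods with probability at most $e^{n'-an'/2}$.

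Now condition on all defects, and on all exchanges outside one untouched neighborhood. An exchange of duration $\tau$ has weight $6t^2e^{-U\tau}$, which integrates to $\tfrac32+o(1)$. Adding it changes the loop weight by a factor between $2^{-4}$ and $2^4$.

Temporarily allow the exchanges inside to overlap, ordering their gates by starting time. Their conditional intensity is then bounded above, and away from the edge of the region it is also bounded below. Such a process lies stochastically between the Poisson processes with those intensities [16]. The true process is obtained by conditioning on no overlaps. That event has probability $1-o(1)$ as $t/U\to0$ at fixed $L$.

By Poisson comparison, a given bond has no exchange in a given interval of length $k$ with probability at most $e^{-ck}$. A chain of length $k$ starts from a given site in a given unit interval with probability at most $C^k/k!$. So $K$-regularity fails with probability at most $L^Ce^{-cK}$.

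For large $R$, the same estimates show that the past of a prospective mixer meets its conditions with conditional probability at least $1/2$. Its prescribed exchanges then occur with conditional probability at least $c(R)>0$. A suitable sequence exists because repeated sweeps over the bonds of the cube give an irreducible aperiodic walk on the permutation group.

Each block has room for $K^{99}$ disjoint attempts. So some block lacks a mixer with probability at most $L^Ce^{-cK}$ as well. Conditioning successively on the untouched neighborhoods, all $n$ boxes are irregular with probability at most

$$
e^{n'-an'/2}+2^{n'}(L^Ce^{-cK})^{n'/2}.
$$

Since $K\ge\log^2L$, this is below $L^{-n}$ when $L$, and then $a$, are large. ∎

### Absence of walls

Here we prove Lemma 2. A $K$-regular region is a circuit of symmetrizers acting on two slots per site. Lines in it move at speed $\lesssim1$. Near $\tau=0$ or $\beta$ we extend the circuit by any regular pattern of exchanges. This changes no $r_e$, because $|\Omega\rangle$ is invariant under permutations. All regions used below fit inside the regular neighborhood of the box.

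**Step 1: two lines seldom meet.** Follow two lines forward under $\mathbb E_0$, and let $f$ be their expected occupation of the slots. Each vertex averages $f$ over its slots, so $\max f$ does not increase.

Suppose $\sum f^2$ drops by $\xi^2$ during a time $K$. Each vertex is an orthogonal projection, so it changes entries by at most $\xi$. Every slot meets $\lesssim1$ vertices, and every bond has an exchange. At the end of the interval, neighboring entries thus differ by $\lesssim\xi$.

If $\max f=\eta$ at that time, some entry within distance $C/\eta$ of the maximum is at most $\eta/2$, because $\sum f=2$. Hence $\xi^2\gtrsim\eta^4$. It follows that $\max f\lesssim\tau^{-1/4}$ after a time $\tau$.

The probability that two given slots are both occupied is at most the product of their entries of $f$ (Ref. [12]; this is Eq. (9) below with all variables equal to 1). So the expected number of common vertices within a time $\tau\ge1$ is $\lesssim\tau^{3/4}$.

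**Step 2: few closed loops meet a slab.** Consider a regular slab of side between $L/2$ and $LK^C$, and of duration $T=L^{1/2}$. Let it be part of *any* network with weight $2^{\#\text{closed loops}}$. We claim that

$$
\mathbb E\,\#\{\text{closed loops meeting the slab}\}\lesssim L^{d-\alpha},\qquad\alpha=\frac1{24(d+2)} . \tag{7}
$$

There are $\lesssim L^d$ passages through the slab, and all but $\lesssim L^{d-1/2}$ run from bottom to top. Changing the permutations in the slab changes the number of closed loops by $\lesssim L^d$. Their law therefore has relative entropy $\mathcal S\lesssim L^d$ with respect to the uniform law.

A *contact* is a vertex together with an ordered pair of passages through it. Divide the slab into time windows of length $\tau_0=T^{1/(d+2)}$. Let $Y$ be the sum, over windows and pairs of passages, of the squared number of contacts.

We have $Y\le C\sum_vY_v$, where $Y_v$ counts the contacts within a time $\tau_0$, including at $v$, among the lines that leave $v$. Here $Y_v\lesssim\tau_0$, and Step 1 gives $\mathbb E_0Y_v\lesssim\tau_0^{3/4}$. The $Y_v$ split into $\lesssim\tau_0^{d+1}$ classes, each independent under $\mathbb E_0$.

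For a sum $W$ of independent variables in $[0,B]$, the entropy inequality gives $\mathbb EW\le B\mathcal S+2\mathbb E_0W$. Hence

$$
\mathbb EY\lesssim L^d\tau_0^{d+2}+L^dT\tau_0^{3/4}\lesssim L^dT\tau_0^{3/4}.
$$

Call a contact *near* if its passages lie on the same loop or strand, at most $k$ passages apart. There are $\lesssim kL^d$ such pairs of passages and $T/\tau_0$ windows. By Cauchy–Schwarz, the expected number of near contacts is $\lesssim L^dT(k\tau_0^{-1/4})^{1/2}$.

Now take a contact whose first passage lies on a closed loop with at most $k$ passages. Either it is near, or transposing its two outgoing lines merges two components and makes it near. This operation is an involution and changes the weight by at most 2. On average, such contacts are thus at most three times as numerous as near ones.

A bottom-to-top passage has $\gtrsim T$ contacts. So the expected number of these short loops is $\lesssim L^d(k\tau_0^{-1/4})^{1/2}+L^{d-1/2}$. Longer loops number $\lesssim L^d/k$. Taking $k=\tau_0^{1/12}$ proves Eq. (7).

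**Step 3: a gradient bound.** Take a spatial cube of side $L$ at some time. Let $\mathcal T_+$ be the circuit of later vertices whose causal past, at that time, lies in the cube. Define $\mathcal T_-$ similarly towards the past. These circuits contain all vertices within distance $cL/K$ of the center, and they last at most $CKL$.

Let $\rho$ be the tensor formed by the rest of the network, so that the loop sum is $\mathcal Z=\operatorname{Tr}(\rho\,\mathcal T_+\mathcal T_-)$. Their Hilbert–Schmidt norms obey

$$
\log\big(\|\rho\|_2\|\mathcal T_-\|_2/\mathcal Z\big)\lesssim L^{d-\alpha}. \tag{8}
$$

To prove this, glue $\rho$ to its mirror image, and let $G$ count the closed loops that cross the seam. Dropping those loops leaves a loop sum of at most $\mathcal Z^2$. In the glued network we therefore have

$$
\|\rho\|_2^2/\mathcal Z^2\le1/\mathbb E\,2^{-G}\le2^{\mathbb EG}.
$$

A line that leaves $\mathcal T_+\mathcal T_-$ cannot turn around or re-enter while it is in the regular region. Every loop counted by $G$ thus meets one of two slabs, placed above and below these circuits, and Eq. (7) applies.

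For $\mathcal T_-$, glue it to its own mirror image. Apply Eq. (7) to the slab just before the cube, shrunk by $CKT$ so that it lies in $\mathcal T_-$. Only $\lesssim L^{d-1/2}$ loops can miss this slab. This proves Eq. (8).

At each vertex $v$ of $\mathcal T_+$, choose two outgoing lines $e,e'$ and insert $\exp[y_v(\sigma^x_e-\sigma^x_{e'})]$. If $\mathsf S$ is the symmetrizer at $v$, then

$$
\|e^{y(\sigma^x_e-\sigma^x_{e'})}\mathsf S\|^2=\|\mathsf S\cosh[2y(\sigma^x_e-\sigma^x_{e'})]\,\mathsf S\|\le e^{8y^2}.
$$

The modified $\mathcal T_+$ thus has operator norm at most $\exp(4\sum_v y_v^2)$. Jensen's inequality in the $\pm$ basis gives

$$
\sum_vy_v(r_{e'}-r_e)\le4\sum_vy_v^2+\log\big(\|\rho\|_2\|\mathcal T_-\|_2/\mathcal Z\big).
$$

Choosing $y_v=(r_{e'}-r_e)/8$ yields $\sum_v(r_e-r_{e'})^2\lesssim L^{d-\alpha}$.

The same argument applies to incoming lines. The incoming and outgoing values of $r$ at a vertex have equal sums, so the bound holds for the full oscillation of $r$ at each vertex.

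We can cover the box and a margin of four blocks by $\lesssim2^{k_*}$ such circuits. A variation $\delta$ within three blocks forces an oscillation $\gtrsim\delta$ at some nearby vertex. Lemma 2 follows. ∎

### Soft pins and stiffness

Fix a history. A *soft pin* of weight $p\le1/4$ and tilt $\phi$ is the insertion, on a line, of

$$
(1-p)+p\,\Pi_\phi,\qquad\Pi_\phi=\tfrac12\begin{pmatrix}1&e^{\phi}\\e^{-\phi}&1\end{pmatrix}.
$$

It is present with prior probability $p$, and it then cuts the line. A strand between pins $b,b'$ has weight $\cosh[(\phi_b-\phi_{b'})/2]$. Boundary points count as permanent pins of tilt zero.

For a system $P$ of soft pins with total weight $|P|$, let $\mathcal Z_P(\phi)$ be the loop sum. The symbols $\mathcal Z_P$, $\mathbb P_P$ and $\mathbb E_P$ refer to zero tilt. Cutting creates no closed loop, so $\mathcal Z_P\le\mathcal Z$, and a pin is present with probability at most $p$. Throughout, pins lie on lines with $r_e\le r_0$, and their total weight on each line is at most $1/4$.

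For a set $X$ of soft pins, let $n_X$ count the strands with exactly one end in $X$. This number is even. Define

$$
\kappa_P(X)=\mathbb E_Pn_X,\qquad\mathcal Q_P(\phi)=\mathbb E_P\sum_{\text{strands }bb'}(\phi_b-\phi_{b'})^2 .
$$

**Stability.** A polynomial is *stable* if it is zero, or has no zeros with all variables in the upper half-plane. We use the following standard facts [12]. Stability is preserved by products, by derivatives, and by fixing a variable at a real value. It is also preserved by averaging over the permutations of variables in which the polynomial is affine. Finally, a real multiaffine stable $F$ satisfies, at real points,

$$
F\,\partial_i\partial_jF\le\partial_iF\,\partial_jF . \tag{9}
$$

Encode $A$ by a variable $x$ and $B$ by 1. The initial state is a product of factors $1+x$, and the final state evaluates at $x=1$. On symmetric polynomials, a bar applies $2\partial_1$ at $x_1=x_2=0$ and then multiplies by $x_1+x_2$. With $\zeta=e^\phi$ and $q=p/(2-p)$, a soft pin acts, up to a constant, by

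$$
F(x)\mapsto(1+q\zeta x)\,F\!\Big(\frac q\zeta+\frac{1-q^2}{x^{-1}+q\zeta}\Big).
$$

All these operations preserve stability. After multiplication by $\zeta$, the last one does so even with $-\zeta$ as an additional variable. We draw two conclusions.

First, give all pins of $X$ the tilt $\log\zeta$. The loop sum becomes $\mathcal Z_P\,\mathbb E_P[(2+\zeta+\zeta^{-1})/4]^{n_X/2}$, and it has no nonreal zeros in $\zeta$. The generating polynomial of $n_X/2$ therefore has only real, nonpositive zeros. So $n_X/2$ is a sum of independent Bernoulli variables, and

$$
\log\frac{\mathcal Z_P(\mathbf 1_X)}{\mathcal Z_P}\le\frac{\sinh^2(1/2)}2\kappa_P(X)\le\frac{\kappa_P(X)}7,\qquad
\mathbb P_P\big[n_X\le\tfrac12\kappa_P(X)\big]\le e^{-\kappa_P(X)/16}. \tag{10}
$$

Second, fix any real tilts and insert $F(x)\mapsto F(z)(x+z')$ on one line. Equation (9) at $z=z'=0$ gives

$$
\langle\sigma^+\rangle\langle\sigma^-\rangle\le\big\langle|A\rangle\langle A|\big\rangle\big\langle|B\rangle\langle B|\big\rangle\le\tfrac14 .
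$$

The two factors on the left are both positive or both zero, according to whether the line can lie on a strand. Thus

$$
\min_\phi\langle\Pi_\phi\rangle=\tfrac12+\sqrt{\langle\sigma^+\rangle\langle\sigma^-\rangle}\le1 .
$$

A new pin can therefore always be tilted so that the loop sum does not increase.

**Adding pins.** In the $\pm$ basis, an untilted pin multiplies the weight by $1-p$ when its line carries $-$. Let $W=\sum_b|\log(1-p_b)|\,\mathbf 1[b\text{ carries }-]$. Without pins, $\mathbb EW\le r_0|P|$. Jensen's inequality bounds $\mathbb E e^{-W}$ from below, and weighting by $e^{-W}$ lowers the mean of $W$. Hence

$$
\mathcal Z_P\ge e^{-r_0|P|}\mathcal Z,\qquad\sum_bp_b\,\mathbb P_P[b\text{ is on a closed loop}]\le2r_0|P| . \tag{11}
$$

Let $P'\supset P$. Starting from the tilt $\mathbf 1_X$, add the new pins one at a time with minimizing tilts, so that $\mathcal Z_{P'}(\phi)\le\mathcal Z_P(\mathbf 1_X)$. Apply Jensen's inequality to the strand weights, using $\log\cosh(s/2)\ge\min(s^2,1)/9$. With Eqs. (10) and (11), the truncation $\bar\phi$ of $\phi$ to $[0,1]$ obeys

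$$
\tfrac19\mathcal Q_{P'}(\bar\phi)\le\log\frac{\mathcal Z_{P'}(\phi)}{\mathcal Z_{P'}}\le\tfrac17\kappa_P(X)+r_0|P'| . \tag{12}
$$

**Neighboring pins.** Take disjoint pairs of pins $(b,b')$ whose lines $e,e'$ are consecutive in a path, and numbers $w_{bb'}\le\min(p_b,p_{b'})$. For $0\le\phi\le1$ we claim

$$
\mathcal Q_P(\phi)\ge\frac1{112}\sum w_{bb'}(\phi_b-\phi_{b'})^2-r_0|P| . \tag{13}
$$

Consider one pair with $\phi_b>\phi_{b'}$. Call a pin high if its tilt exceeds their midpoint, and low otherwise. Define two events:

- $\mathcal A$: no soft pin is present on $e$ or $e'$, and $e$ lies on a strand.
- $\mathcal A'$: no soft pin is present on $e$ or $e'$, and either the strand of $e$ has a low end or that of $e'$ has a high end.

We have $\mathbb P_P[\mathcal A]\ge\frac12-\mathbb P_P[b\text{ is on a closed loop}]$.

On $\mathcal A\setminus\mathcal A'$, the strand of $e$ has two high ends, while $e'$ lies on a closed loop or has two low ends. Transposing the two components at their common vertex produces $\mathcal A'$. There are at most three transpositions there, so $\mathbb P_P[\mathcal A]\le7\,\mathbb P_P[\mathcal A']$.

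On $\mathcal A'$, switching on $b$ or $b'$ creates a strand at that pin with tilt difference at least $|\phi_b-\phi_{b'}|/2$. It multiplies the weight by at least $w_{bb'}$. Each strand is counted at most twice, so summing over pairs and using Eq. (11) gives Eq. (13).

The bound also allows $b'$ to be a boundary point at the end of the line $e$. In that case $b$ is joined to it directly with probability at least $3p_b/4$.

**Proposition.** *There are absolute constants $r_0,c_1,c_2>0$ with the following property. Suppose a random path to the boundary uses only lines with $r_e\le r_0$, and*

$$
w_0\,\mathbb E\sum_j(j+1)^{8/5}\mathbf 1[e_j=e]\le c_1\quad\text{for all }e .
$$

*For each possible path $\gamma$, put a pin of weight $w_\gamma=w_0\operatorname{Prob}(\gamma)$ on its first line. This system $P_0$ satisfies $\kappa_{P_0}(P_0)\ge c_2w_0$.*

*Proof.* Take $c_2=10^{-5}$, $\lambda=10^{16}$, $g=\lambda^{3/2}$ and $r_0=c_2/(100\lambda g)$. Repeat the last line of each path twice. Parametrize the path by $[0,1]$, giving step $j$ the length $\rho_j=(j+1)^{-16/15}/16$ and the last step any remainder.

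A *stage-$k$ arrangement* consists of a pin system $P$, a set $X$, and one interval of length $\lambda^{-k}$ on each of some of the paths. Each interval has its own two end pins, of weight $g^kw_\gamma$, and exactly one of them lies in $X$. The mass of the arrangement is $w=\sum g^kw_\gamma$, and we require $|P|\le8\lambda w$. At stage 0 we take $P=X=P_0$, and the second end of each interval is the boundary.

An interval is *finished* if its ends lie in the same or consecutive steps. We pass to the next stage only by dividing each unfinished interval into $\lambda$ equal parts, and placing new pins of weight $g^{k+1}w_\gamma$ at the $\lambda+1$ division points.

An unfinished interval that meets step $j$ has length $\lambda^{-k}\ge\rho_{j+1}$. Over all stages, that step therefore receives weight at most $C(j+1)^{8/5}w_\gamma$. For small $c_1$, no line ever carries more than $1/4$.

We prove $\kappa_P(X)\ge c_2w$ for all arrangements reached in this way, by downward induction on $k$. If finished intervals carry at least half the mass, Eq. (13) with $\phi=\mathbf 1_X$ gives

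$$
\kappa_P(X)\ge w/224-8\lambda r_0w\ge c_2w .
$$

This covers all large $k$.

Otherwise subdivide, obtaining $P'$ with $|P'|\le2\lambda gw$. Suppose that $\kappa_P(X)<c_2w$. Equation (12) then gives

$$
\mathcal Q_{P'}(\bar\phi)\le2c_2w . \tag{14}
$$

At each end of a subdivided interval, pair the old pin with the new one, with $w_{bb'}=g^kw_\gamma$. Equations (13) and (14) give $\sum w_{bb'}(\bar\phi_b-\bar\phi_{b'})^2\le227c_2w$. By Cauchy–Schwarz, $\sum w_{bb'}|\bar\phi_b-\bar\phi_{b'}|\le w/8$.

So for at least half of all $u\in(0,1)$, the set $X_u=\{\bar\phi>u\}$ separates end pairs of total mass at most $w/4$. The old ends of each interval have tilts 0 and 1. For these $u$, intervals of total mass at least $w/4$ must therefore contain two consecutive new pins separated by $X_u$.

Choosing one such subinterval in each gives a stage-$(k+1)$ arrangement of mass $w'\ge gw/4$, and $|P'|\le8\lambda w'$ as required. By induction, $\kappa_{P'}(X_u)\ge c_2gw/4$. Integrating over $u$,

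$$
\mathbb E_{P'}\sum_{\text{strands}}|\bar\phi_b-\bar\phi_{b'}|\ge c_2gw/8 .
$$

Only strands ending at a soft pin contribute, and their expected number is at most $2|P'|$. Cauchy–Schwarz now gives

$$
\mathcal Q_{P'}(\bar\phi)\ge\frac{(c_2gw/8)^2}{4\lambda gw}=\frac{c_2^2\sqrt\lambda}{256}\,w>2c_2w ,
$$

which contradicts Eq. (14). ∎

### Order at a mixer

Here we prove Lemma 3. For large $R$, Eq. (3) lets us apply the Proposition with $w_0=R^{1/5}$. Put $\kappa_0=c_2w_0$.

Given all permutations outside the mixer, two of its overall permutations that differ by a transposition have probabilities within a factor 8. Call a leg of the mixer *anchored* if the line leading outwards from it reaches the boundary before returning to the mixer. Let $\mathcal B$ be the event that fewer than $\kappa_0/2$ legs are anchored.

Distinct strands from $P_0$ to the boundary correspond to distinct anchored legs. Equation (10) therefore gives $\mathbb P_{P_0}[\mathcal B]\le e^{-\kappa_0/16}$.

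To remove the pins, let $G$ count the closed loops through the mixer in their absence. The pins lower the weight of a configuration by at most a factor $2^G$, and $\mathcal Z_{P_0}\le\mathcal Z$. Thus

$$
\mathbb P[\mathcal B,\ G\le\kappa_0/32]\le e^{-\kappa_0/32}.
$$

Now reveal the permutation of the mixer one line at a time. When $j$ choices remain, each has probability at most $8/j$, and at most one closes a loop. So $\mathbb EG\le C\log R$, and Markov's inequality gives $\mathbb P[\mathcal B]\le C\kappa_0^{-1}\log R$.

Outside $\mathcal B$, one side of the mixer, incoming or outgoing, has at least $\kappa_0/4$ anchored legs. Suppose a leg $e$ on that side lies on a closed loop. Transpose its partner with that of an anchored leg $e'$ on the same side. Afterwards, $e'$ is the first anchored leg reached by following $e$ outwards.

These outcomes are disjoint for different $e'$. So $e$ lies on a closed loop with conditional probability at most $32/\kappa_0$. The two sides have equally many legs on closed loops. The average of $r_e$ over the incoming lines is therefore at most

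$$
\mathbb P[\mathcal B]+32/\kappa_0\le CR^{-1/5}\log R .\qquad∎
$$

### Routes through space-time

Here we prove Lemma 4. A box is *clear* if no box of the same level and layer within two columns of it is bad. A *route* is a sequence of clear boxes of one level. It descends one layer per step, and moves at most one column in each direction.

**Refinement.** The *ports* of a level-$(k+1)$ box are its $\nu^d$ columns of level-$k$ boxes. Let $A$ be clear, and let $A'$ be one of the $3^d$ possible next boxes. For ports $p$ of $A$ and $p'$ of $A'$, define the *track* that occupies the column

$$
\big\lfloor(1-i/2\nu)\,p+(i/2\nu)\,p'\big\rfloor
$$

in the $i$th sublayer from the top of $A$, for $0\le i<2\nu$. For uniform $p,p'$, it visits any given level-$k$ box with probability at most $(2/\nu)^d$.

At most $25^d\theta\nu^d$ of the boxes it could visit are not clear. So at most a fraction $50^d\theta$ of the tracks are blocked by such a box. Call $p$ *open* if, for each choice of $A'$, at most a quarter of its tracks are blocked. By the choice of $\theta$, at least three quarters of the ports of $A$ are open.

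From an open port, at least half of the ports of a clear $A'$ are therefore open and reached by an unblocked track. Choosing uniformly among them at each step refines a level-$(k+1)$ route into a level-$k$ route. Below the earliest layer we use a fictitious box with all ports open.

**Live blocks.** Start from the one-box route formed by the whole system, and refine down to level 0 from any open initial ports. A block is live if some such sequence of refinements visits it.

Given a live block, fix a sequence of refinements leading to it. Keep the current track at each level, and draw all later choices afresh, from the top level downwards.

Two or more level-$(k+1)$ layers further down, the pair $(p,p')$ has density at most 4 relative to uniform, given the coarser route. Passing from level $k+1$ to level $k$ there multiplies the largest visiting probability by at most $4\cdot3^d(2/\nu)^d$. For $s\ge2(2\nu)^k$, a block $s$ layers down is thus visited with probability at most $(4\cdot6^d\nu^{-d})^k$. Since $d\ge2$, this gives $C_\nu s^{-1.9}$ for large $\nu$.

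Finally, consider a block such that, for every $k$, no bad level-$k$ box lies within three level-$(k+1)$ boxes of its level-$(k+1)$ ancestor. At each level, all tracks from that ancestor and from its immediate neighbors are unblocked, and all their ports are open. Choosing vertical tracks shows, from the top level downwards, that the block is live. This condition fails for at most a fraction $C_\nu\sum_kb_k$ of the blocks. ∎
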